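\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem-non}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\AD}{AD}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\BMO}{BMO}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M^{3\times3}}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\sP}{\mathcal P}
\newcommand{\Om}{\Omega}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\DD}{\mathrm D}
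\newcommand{\id}{\mathbf{id}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bk}{\mathbf k}
\newcommand{\bp}{\mathbf p}
\newcommand{\bt}{\mathbf t}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}

\begin{document}

\title[Knots and Elasticity]{Knots and Elasticity: Nonuniqueness of Minimizers for Every Material in Ball's Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

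\begin{abstract}
The displacement problem of three-dimensional Nonlinear Elasticity is considered for a homogeneous body with no body force. It is shown that no stored-energy density to which Ball's existence theory applies has unique minimizers on all bodies that are topological balls. For every such density, compressible or incompressible, there is a smooth body diffeomorphic to a ball, and a smooth injective boundary displacement, for which the energy has two absolute minimizers. The body can be chosen to have, in addition, any prescribed number of local minimizers when its boundary is held fixed. Under a growth condition satisfied by all Ogden materials, any body can be altered near one boundary point, with no change in its topology, so as to have any prescribed number of absolute minimizers. The proofs use an integer invariant of $W^{1,2}$-mappings that comes from the group of the trefoil knot.
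\end{abstract}

\maketitle

\section{Introduction}

Fritz John \cite{Jo72} proved in 1972 that a hyperelastic body whose boundary displacement is prescribed has at most one smooth equilibrium with uniformly small strain. D.~E.~Spector \& S.~J.~Spector \cite{SS19,SS21} extended his argument to the mixed problem, to neighborhoods of other stable equilibria and, for equilibria in tension, to $\BMO$-neighborhoods in strain space. Each of these theorems restricts the solutions that are compared. The question behind them is whether a suitable constitutive hypothesis would make such restrictions unnecessary.

Some condition on the body is certainly needed. John \cite{Jo64} observed that the inner boundary of an annulus can be turned through a full revolution, and Post \& Sivaloganathan \cite{PS97} and Taheri \cite{Ta05} obtained local minimizers from homotopy classes of this kind. A ball has no such classes. Ball \cite[Problem~8]{Ba02}, \cite[\S1.4]{Ba10} therefore asked whether minimizers, or smooth equilibria, of the displacement problem are unique when the body is homeomorphic to a ball and the stored energy is strictly polyconvex.

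Uniqueness is known for affine boundary values on star-shaped bodies (Knops \& Stuart \cite{KS84}, Taheri \cite{Ta03}), for minimizers with small data (Zhang \cite{Zh91}, Campos Cordero \& Kristensen \cite{CK26}), and under conditions on a given equilibrium (Sivaloganathan \& Spector \cite{SiS18}). In the other direction, Spadaro \cite{Sp09} found a strictly polyconvex integral on a disk with two minimizers, although his example does not obey the constraints of elasticity. Very recently Hor\'ak \& Kru\v z\'ik \cite{HK26}, building on an unstable equilibrium of De~Lorenzis, Martin, \& Neff, found two analytic, injective equilibria on a round ball for one particular polyconvex energy. They record that Ball's question for minimizers remains open. Examples with a particular energy also leave open the possibility that a better constitutive hypothesis restores uniqueness.

We answer the question for minimizers, and we do so for all materials at once. By \emph{Ball's class} we mean the polyconvex stored energies that become infinite as the Jacobian tends to zero and have the coercivity required by the existence theory of \cite{Ba77,MQY94} (see Definition~\ref{def:class}).

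\begin{theorem-non}
Let $W$ be any stored-energy density in Ball's class and let $N\ge1$. Then there is a smooth body $\Om\subset\R^3$, diffeomorphic to a ball, such that:
\begin{enumerate}
\item[(a)] for some smooth, injective boundary displacement the energy has at least two absolute minimizers; and
\item[(b)] for zero boundary displacement the energy has at least $N$ local minimizers.
\end{enumerate}
\end{theorem-non}

No material symmetry, differentiability, or upper growth bound is assumed, and incompressible materials are included. Thus no strengthening of polyconvexity within Ball's class can give uniqueness on all topological balls. Under a mild growth condition we obtain more (Theorem~\ref{thm:many}). Every smooth body can be modified in an arbitrarily small neighborhood of a boundary point, without changing its diffeomorphism type, so that one displacement problem has $N$ absolute minimizers.

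The mechanism is as follows. Drill a knotted tunnel through a ball and clamp its wall. Rotate the part of the body that contains the knot through one revolution, and rotate a thin sleeve around the tunnel back again. The resulting deformation is the identity on the boundary, but it acts on the knot group by conjugation with a meridian and so it cannot be undone. Now interrupt the tunnel by a thin membrane of material. The body is once more a ball, and the twist can be undone, but only by forcing a definite amount of material into the membrane. This requires a large energy, for any material that resists total compression. The membrane is not moved by the twist, so the twisted state has an energy that is independent of the thickness of the membrane. One thus obtains separated energy wells. A closed loop of boundary displacements permutes the wells, and somewhere along the loop two of them must have the same depth.

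Several ingredients have precedents. Minimization in homotopy classes is as in \cite{PS97,Ta05}. Rotation about an axis is Gramain's \cite{Gr77} loop in the space of knots. Thin perturbations that change the topology of a domain while preserving solutions were used for semilinear equations by Dancer \cite{Da88} and by Jimbo \& Morita \cite{JM96}. That $W^{1,2}$-mappings act on fundamental groups, stably under weak convergence, is due to White \cite{Wh88}; we give a short proof of the version that we need. The role of the knot is to supply a twist that is trivial on a \emph{connected} boundary, which is what allows the body to be completed to a ball.

In Section~\ref{sec:prelim} we construct the twists, and in Section~\ref{sec:wind} we define a winding number that detects them. Section~\ref{sec:NLE} contains the constitutive hypotheses and the construction of the energy wells. The nonuniqueness theorems are stated and proved in Section~\ref{sec:main}. In Section~\ref{sec:small} we note that the strain bound in John's theorem can be chosen independently of the body, so that these phenomena cannot occur at small strain.

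\section{Preliminaries}\label{sec:prelim}

A \emph{body} is a bounded, connected, open set $\Om\subset\R^3$ with $C^\infty$ boundary. We write $B_\rho$ for the open ball of radius $\rho$ about the origin, $|A|$ for Lebesgue measure, and $\id$ for the identity mapping. The norms of $L^2(\Om)$ and $L^2(\R^3)$ are $\|\cdot\|_{2,\Om}$ and $\|\cdot\|_2$. The space $\M$ of real $3$ by $3$ matrices has inner product $\bF:\bG=\tr(\bF\bG^{\mathrm T})$. Its subsets $\M_+$ and $\SL(3)$ consist of the matrices with positive and with unit determinant, and $\cof\bF$ is the cofactor matrix of $\bF$.

\subsection{Two Known Results}

The first is due to M\"uller, Qi, \& Yan \cite[Theorem~3.2 and Lemma~4.1]{MQY94}.

\begin{proposition}\label{prop:MQY}
Let $U\subset\R^3$ be bounded and open.
\begin{enumerate}
\item[(i)] Let $\bu\in W^{1,2}(U;\R^3)$ with $\cof\nabla\bu\in L^{3/2}$, and let $\bg\in C^1(\R^3;\R^3)$ be bounded with bounded gradient. Then, for all $\eta\in C^\infty_c(U)$,
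\[
\int_U(\operatorname{div}\bg)(\bu)\,(\det\nabla\bu)\,\eta\dd\bx=-\int_U\bg(\bu)\cdot(\cof\nabla\bu)\nabla\eta\dd\bx .
\]
\item[(ii)] Let $\bu_j\rightharpoonup\bu$ in $W^{1,2}(U;\R^3)$, with $\cof\nabla\bu_j$ bounded in $L^{3/2}$ and $\det\nabla\bu_j\ge0$ a.e. Then $\cof\nabla\bu_j\rightharpoonup\cof\nabla\bu$ in $L^{3/2}(U)$, and $\det\nabla\bu_j\rightharpoonup\det\nabla\bu$ in $L^1$ on compact subsets of $U$.
\end{enumerate}
\end{proposition}

The second is Lebesgue's covering theorem (see \cite[Chapter~IV]{HW41}).

\begin{proposition}\label{prop:Leb}
If a closed cube in $\R^N$ is covered by finitely many closed sets, none of which meets two opposite faces, then some point belongs to $N+1$ of the sets.
\end{proposition}

\subsection{Twisting about a Knot}\label{sec:twist}

Fix a smooth trefoil knot $K\subset\R^3$ that coincides with the $x_3$-axis in the shell $1\le|\bx|\le5$ and whose part outside $B_1$ is a planar arc. All of the knotting thus takes place in $B_1$. Let $\gamma$ be an arc-length parametrization of $K$ with $\gamma'=\be_3$ in the shell, and let $r(\bx)$ be the distance from $\bx$ to $K$. Fix $a\in(0,1/20)$ so small that $\{r\le4a\}$ is an embedded tubular neighborhood of $K$, and set
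\[
T:=\{\bx:r(\bx)\le a\},\qquad S:=\{\bx:|\bx|\le3,\ r(\bx)\ge2a\}.
\]
For $r(\bx)<4a$ let $\gamma(s)$ be the point of $K$ nearest to $\bx$ and define
\[
\bX(\bx):=\frac{2\pi}{j(\bx)}\,\gamma'(s)\times\big(\bx-\gamma(s)\big),\qquad j(\bx):=1-\gamma''(s)\cdot\big(\bx-\gamma(s)\big)>0 .
\]
In tubular coordinates $(r,\theta,s)$ the volume element is $rj\dd r\dd\theta\dd s$ and $\bX=2\pi j^{-1}\partial_\theta$. Moreover, $j$ has mean value one in $\theta$. Hence $\bX$ is divergence free, and its orbits are the meridian circles of the tube, each traversed in unit time. Where $5/4\le|\bx|\le9/2$ we have $\bX=2\pi\,\be_3\times\bx$.

Choose $\chi,\zeta\in C^\infty(\R)$ with $\chi=1$ on $(-\infty,2]$, $\chi=0$ on $[3,\infty)$, $\zeta=1$ on $(-\infty,2a]$, and $\zeta=0$ on $[3a,\infty)$. Let $\bQ_t$ be the rotation about the $x_3$-axis through the angle $2\pi t$. Let $\tau_t$ be the flow of the vector field $-\zeta(r(\bx))\chi(|\bx|)\bX(\bx)$, extended by zero, and define
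\[
\sigma_t(\bx):=\bQ_{t\chi(|\bx|)}\bx,\qquad \phi_t:=\sigma_t\circ\tau_t,\qquad \psi_t:=\bQ_{-t}\circ\phi_t .
\]
The mapping $\phi_t$ rotates the knot. The mapping $\psi_t$ leaves the knot in $B_4$ in place and turns the tube around it.

\begin{lemma}\label{lem:twist}
The mappings $\phi_t$ and $\psi_t$ are smooth volume-preserving diffeomorphisms of $\R^3$ that depend smoothly on $t$, and $\phi_t=\id$ outside $B_3$. Moreover:
\begin{enumerate}
\item[(i)] for $k\in\Z$ we have $\psi_k=\phi_k$, $\phi_k=\id$ outside $S$, and
\[
\phi_{t+k}=\phi_t\circ\phi_k,\qquad\psi_{t+k}=\psi_t\circ\phi_k;
\]
\item[(ii)] $\psi_t$ is the flow of a vector field $\bY$ that is equal to $-\bX$ in $B_{9/2}\cap\{r\le2a\}$ and to $-2\pi\,\be_3\times\bx$ outside $B_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The factor $\zeta\chi$ is constant on each meridian circle, so $\tau_t$ preserves volume, as does $\sigma_t$. Both mappings preserve $B_2$. Outside $B_2$ each is a rotation about the $x_3$-axis through an angle that depends only on $|\bx|$ and $x_3$, so they commute there. In $B_2$ both $\sigma_k$ and $\bQ_{-t}\circ\sigma_t$ are the identity. Consequently $\sigma_k$ and $\bQ_{-t}\circ\sigma_t$ commute with the flow $\tau$ everywhere. This yields the composition rules, and it shows that $\psi_t$ is the flow of
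\[
\bY=2\pi(\chi-1)\,\be_3\times\bx-\zeta\chi\bX ,
\]
which gives (ii). Finally, let $r(\bx)\le2a$. If $\bx\in B_2$, then $\tau_k$ and $\sigma_k$ both fix $\bx$. If $\bx\notin B_2$, they rotate $\bx$ through opposite angles. In either case $\phi_k(\bx)=\bx$.
\end{proof}

\subsection{The Knot Group}

Fix $\bp$ with $|\bp|=3/2$ and $r(\bp)=3a/4$. Let $\Gamma:=\pi_1(\R^3\setminus K,\bp)$, and let $m\in\Gamma$ be the class of the meridian $t\mapsto\tau_{-t}(\bp)$, $0\le t\le1$. We use the following classical facts about the trefoil (see, e.g., \cite[Chapter~3]{BZ03}). There is a $b\in\Gamma$, conjugate to $m$, such that
\[
\Gamma=\langle m,b\mid mbm=bmb\rangle .
\]
The element $(mb)^3$ is central and, like $m$, it is represented by a loop on the torus $\{r=3a/4\}$. The presentation shows that
\[
\rho(m)=\bA:=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \rho(b)=\bB:=\begin{pmatrix}1&0\\-1&1\end{pmatrix}
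\]
defines a homomorphism $\rho:\Gamma\to\SL(2,\Z)$, with $(\bA\bB)^3=-\bI$.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item[(i)] For $k\in\Z$, $\phi_k$ induces the automorphism $g\mapsto m^kgm^{-k}$ of $\Gamma$.
\item[(ii)] If a homomorphism $h:\Gamma\to\Gamma$ fixes $m$ and $(mb)^3$, then there is a unique $k\in\Z$ such that $\rho(h(b))=\bA^k\bB\bA^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The part of $K$ outside $B_1$ is unknotted. By van Kampen's theorem, every element of $\Gamma$ is therefore represented by a loop $\alpha$ in $B_2\setminus K$. For such a loop $\phi_k\circ\alpha=\tau_k\circ\alpha$. The loops $\tau_t\circ\alpha$, with $t$ between $0$ and $k$, form a homotopy in $\R^3\setminus K$ during which the base point traces $m^{-k}$. This proves (i).

(ii) The matrix $\bB':=\rho(h(b))$ is conjugate to $\bA$, so it has trace $2$. The matrix $\bM:=\bA\bB'$ satisfies $\bM^3=-\bI$. By the Cayley--Hamilton theorem, either $\tr\bM=1$ or $\bM=-\bI$. The latter would give $\tr\bB'=-2$. Hence $1=\tr\bM=2+B'_{21}$. Since $\det\bB'=1$, we conclude that
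\[
\bB'=\begin{pmatrix}1-k&k^2\\-1&1+k\end{pmatrix}=\bA^k\bB\bA^{-k},\qquad k:=B'_{22}-1 .\qedhere
\]
\end{proof}

\section{A Winding Number for Sobolev Mappings}\label{sec:wind}

Deformations of finite energy need not be continuous. We now show that the twists $\phi_k$ can nevertheless be detected in $W^{1,2}$. Let $\V$ be the set of mappings $\bv$ with $\bv-\id\in W^{1,2}(\R^3;\R^3)$ such that
\begin{equation}\label{eq:V}
\bv(\bx)=\bx\ \text{ for a.e. }\bx\in T,\qquad \bv(\bx)\notin\operatorname{int}T\ \text{ for a.e. }\bx\notin T .
\end{equation}
If $\xi$ is a smooth, compactly supported diffeomorphism that fixes each point of $T$, and $\bv\in\V$, then $\xi\circ\bv\in\V$.

\begin{proposition}\label{prop:wind}
There are a function $\kappa:\V\to\Z$ and a constant $c_0>0$ such that:
\begin{enumerate}
\item[(i)] $\kappa(\id)=0$, and $\kappa(\phi_k\circ\bv)=\kappa(\bv)+k$ for all $\bv\in\V$ and $k\in\Z$;
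\item[(ii)] if $\kappa(\bv)\ne\kappa(\bw)$, then $\|\bv-\bw\|_2^2+\|\bv-\bw\|_2\|\nabla\bv-\nabla\bw\|_2\ge c_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z:=B_{a/8}$. The ball $\bp+Z$ lies in $(\operatorname{int}T)\setminus K$. A loop $\bff$ in $\R^3\setminus K$ that is based at any point of this ball therefore determines an element $[\bff]\in\Gamma$. By a \emph{test loop} we mean a Lipschitz loop $\alpha:[0,1]\to\{r\ge3a/4\}$ based at $\bp$. The set $\{r\ge3a/4\}$ is a smooth manifold with boundary and a deformation retract of $\R^3\setminus K$. Hence every element of $\Gamma$ is represented by a test loop, and test loops in the same class are joined by a Lipschitz homotopy through test loops.

For $\bv\in\V$ and a test loop $\alpha$ define
\[
\bff_\bz(s):=\bv\big(\alpha(s)+\bz\big),\qquad \bz\in Z .
\]
Mollification and Fubini's theorem show that, for a.e.\ $\bz$, this function is in $W^{1,2}(0,1)$ with derivative $\nabla\bv(\alpha+\bz)\alpha'$. They also show that its continuous representative, which depends measurably on $\bz$, is a loop based at $\bp+\bz$. By \eqref{eq:V} this loop lies in $\{r\ge a/2\}$. Thus $[\bff_\bz]$ is defined for a.e.\ $\bz$ and is a measurable function of $\bz$.

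Suppose that two such loops $\bff$ and $\bg$ have different classes. Then the linear homotopy between them meets $K$, and so, with norms in $L^2(0,1)$,
\[
\tfrac14a^2\le\max|\bff-\bg|^2\le\|\bff-\bg\|^2+2\|\bff-\bg\|\,\|\bff'-\bg'\| .
\]
For two families $\bff_\bz$ and $\bg_\bz$, $\bz\in E\subset Z$, the Cauchy--Schwarz inequality now yields
\begin{equation}\label{eq:key}
\big|\{\bz\in E:[\bff_\bz]\ne[\bg_\bz]\}\big|\le4a^{-2}\big(I_0^2+2I_0I_1\big),
\end{equation}
where
\[
I_0^2:=\int_E\|\bff_\bz-\bg_\bz\|^2\dd\bz,\qquad I_1^2:=\int_E\|\bff'_\bz-\bg'_\bz\|^2\dd\bz .
\]
We shall use \eqref{eq:key} three times.

\emph{Step 1: the class does not depend on $\bz$.} Take $\bg_\bz=\bff_{\bz+\bh}$ and $E=Z\cap(Z-\bh)$. Then $I_0\le C|\bh|$ and
\[
I_1\le C\|\nabla\bv(\cdot+\bh)-\nabla\bv\|_2\to0\quad\text{as }\bh\to\mathbf0 .
\]
The right-hand side of \eqref{eq:key} is therefore $o(|\bh|)$. It follows that, for each $g\in\Gamma$, the characteristic function of $\{\bz:[\bff_\bz]=g\}$ has zero distributional gradient in $Z$. Since $\Gamma$ is countable, $[\bff_\bz]$ is a.e.\ equal to one element of $\Gamma$, which we denote by $\bv_*(\alpha)$.

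\emph{Step 2: $\bv_*$ is a homomorphism.} Let $\alpha_\lambda$ be a Lipschitz homotopy of test loops, and apply \eqref{eq:key} with $E=Z$ to the families given by $\alpha_\lambda$ and $\alpha_{\lambda'}$. Here $I_0\le C|\lambda-\lambda'|$ and $I_1\le C$. When $|\lambda-\lambda'|$ is small the right-hand side is less than $|Z|$, and Step~1 gives $\bv_*(\alpha_\lambda)=\bv_*(\alpha_{\lambda'})$. Thus $\bv_*(\alpha)$ depends only on $[\alpha]$. The construction respects concatenation, so $\bv_*:\Gamma\to\Gamma$ is a homomorphism.

If $\alpha$ lies on $\{r=3a/4\}$, then $\alpha+\bz$ lies in $T$, where $\bv=\id$. Hence $\bv_*$ fixes $m$ and $(mb)^3$. By Lemma~\ref{lem:alg}(ii) we may define $\kappa(\bv)\in\Z$ by
\[
\rho(\bv_*(b))=\bA^{\kappa(\bv)}\bB\bA^{-\kappa(\bv)} .
\]
Clearly $\kappa(\id)=0$. The loops associated with $\phi_k\circ\bv$ are $\phi_k\circ\bff_\bz$. Lemma~\ref{lem:alg}(i) then gives $(\phi_k\circ\bv)_*(b)=m^k\bv_*(b)m^{-k}$, which proves (i).

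\emph{Step 3: separation.} Fix a test loop that represents $b$, and apply \eqref{eq:key} with $E=Z$ to the families given by $\bv$ and $\bw$. Now $I_0\le\|\bv-\bw\|_2$ and $I_1\le C\|\nabla\bv-\nabla\bw\|_2$. If $\kappa(\bv)\ne\kappa(\bw)$, the left-hand side of \eqref{eq:key} is $|Z|$. This proves (ii).
\end{proof}

\subsection{Several Knots}\label{sec:several}

The knot $K$, the tube $\{r\le4a\}$, and $B_5$ are contained in some closed ball. Take $N$ translated and rescaled copies of this ball that are pairwise disjoint. The $i$-th copy has its own $T^i$, $S^i$, $\phi^i_t$, $\V^i$, and $\kappa^i$. For $\bt\in\R^N$ we write
\[
T:=\bigcup_iT^i,\quad S:=\bigcup_iS^i,\quad\V:=\bigcap_i\V^i,\quad\kappa:=(\kappa^1,\dots,\kappa^N),\quad\phi_\bt:=\phi^1_{t_1}\circ\dots\circ\phi^N_{t_N}.
\]
If $l\ne i$, then $\phi^l_t$ fixes $T^i$ for all $t$. For $\bv\in\V^i$ the path $t\mapsto\phi^l_t\circ\bv$ in $\V^i$ is continuous in $L^2$, with locally bounded gradients in $L^2$. By Proposition~\ref{prop:wind}(ii), $\kappa^i$ is constant along it. Consequently
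\begin{equation}\label{eq:shift}
\kappa(\phi_\bk\circ\bv)=\kappa(\bv)+\bk\qquad\text{for all }\bv\in\V,\ \bk\in\Z^N .
\end{equation}

\section{Nonlinear Elasticity}\label{sec:NLE}

\subsection{The Constitutive Relation}

The body is composed of a homogeneous hyperelastic material with stored-energy density $W:\M_+\to[0,\infty]$, a Borel function.

\begin{hypothesis}\label{hyp}
We assume that:
\begin{enumerate}
\item $W(\bF)\ge c|\bF|^2-C$ for some $c>0$ and $C\ge0$;
\item $\lambda(s):=\inf\{W(\bF):0<\det\bF\le s\}\to\infty$ as $s\to0^+$; and
\item $W$ is bounded on compact subsets of $\SL(3)$.
\end{enumerate}
\end{hypothesis}

\begin{definition}\label{def:class}
We say that $W$ is in \emph{Ball's class} if it satisfies Hypothesis~\ref{hyp} and
\[
W(\bF)=\Phi(\bF,\cof\bF,\det\bF)\ge c|\cof\bF|^{3/2}-C
\]
for some $c>0$, some $C\ge0$, and some convex, lower semicontinuous $\Phi:\M\times\M\times(0,\infty)\to[0,\infty]$.
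\end{definition}

In one of our two theorems we shall also assume that there is a $\Lambda>0$ such that
\begin{equation}\label{eq:growth}
W(\bG\bF)\le W(\bF)+\Lambda|\bG-\bI|\big(W(\bF)+1\big)
\end{equation}
for all $\bF\in\M_+$ and all $\bG\in\SL(3)$ with $|\bG-\bI|\le1/\Lambda$.

\begin{remark}
1.~Incompressible materials are included: one sets $W=\infty$ off $\SL(3)$. 2.~Up to an additive constant, Ball's class contains the Ogden materials
\[
W(\bF)=\sum_ia_i\tr(\bF^{\mathrm T}\bF)^{p_i/2}+\sum_lb_l\tr\big(\cof(\bF^{\mathrm T}\bF)\big)^{q_l/2}+h(\det\bF).
\]
Here $a_i,b_l>0$, $p_i,q_l\ge1$, $\max p_i\ge2$, $\max q_l\ge3/2$, and $h:(0,\infty)\to[0,\infty)$ is convex with $h(0^+)=\infty$. The Mooney--Rivlin material is a special case. These energies satisfy \eqref{eq:growth}, since $\det(\bG\bF)=\det\bF$. 3.~By Gronwall's inequality, \eqref{eq:growth} also follows from the condition $|\DD W(\bF)\bF^{\mathrm T}|\le C(W(\bF)+1)$ of \cite{Ba02}.
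\end{remark}

\subsection{Admissible Deformations and Energy Minimizers}

Let $\Om$ be a body and $\bd$ a smooth volume-preserving diffeomorphism of $\R^3$. The \emph{admissible deformations} and the \emph{total energy} are
\begin{gather*}
\AD(\Om,\bd):=\{\bu\in W^{1,2}(\Om;\R^3):\cof\nabla\bu\in L^{3/2},\ \det\nabla\bu>0\text{ a.e.},\ \bu=\bd\text{ on }\partial\Om\},\\
\E(\bu):=\int_\Om W(\nabla\bu)\dd\bx .
\end{gather*}
When $W$ is in Ball's class, the integrability required of $\nabla\bu$ and $\cof\nabla\bu$ follows from $\E(\bu)<\infty$. An \emph{absolute minimizer} minimizes $\E$ in $\AD(\Om,\bd)$. A \emph{local minimizer} has finite energy and minimizes $\E$ among the admissible deformations in some $L^2(\Om)$-neighborhood of itself. It is then also a strong ($L^\infty$) and a weak ($W^{1,\infty}$) local minimizer. We always extend $\bu\in\AD(\Om,\bd)$ to $\R^3$ by $\bd$.

The next two lemmas are standard consequences of Proposition~\ref{prop:MQY}.

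\begin{lemma}\label{lem:cov}
If $\bu\in\AD(\Om,\bd)$ and $A\subset\R^3$ is a Borel set, then
\[
\int_{\{\bx\in\Om:\,\bu(\bx)\in A\}}\det\nabla\bu\dd\bx=|A\cap\bd(\Om)| .
\]
In particular, $\bu(\bx)\in\bd(\Om)$ for a.e.\ $\bx\in\Om$.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\R^3)$. The gradient of its Newtonian potential is a smooth, bounded field $\bg$ with bounded gradient and $\operatorname{div}\bg=f$. Apply Proposition~\ref{prop:MQY}(i) on a large ball, with $\eta=1$ near $\overline\Om$, first to $\bu$ and then to $\bd$. The right-hand sides agree. Thus $\int_\Om f(\bu)\det\nabla\bu\dd\bx=\int_{\bd(\Om)}f\dd\by$ for all such $f$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:lsc}
Let $W$ be in Ball's class, let $\bd_j\to\bd$ in $C^1(\overline\Om;\R^3)$, and let $\bu_j\in\AD(\Om,\bd_j)$ have bounded energies. Then a subsequence converges in $L^2(\Om)$. Any such limit $\bu$ belongs to $\AD(\Om,\bd)$ and satisfies $\E(\bu)\le\liminf\E(\bu_j)$ along that subsequence.
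\end{lemma}

\begin{proof}
The sequence is bounded in $W^{1,2}$, so the convergence is also weak in $W^{1,2}$. Thus $\bu=\bd$ on $\partial\Om$ and Proposition~\ref{prop:MQY}(ii) applies. If $\det\nabla\bu$ vanished on a compact set of positive measure, then $\det\nabla\bu_j\to0$ in $L^1$ on that set, contrary to (2) of Hypothesis~\ref{hyp}. Hence $\det\nabla\bu>0$ a.e. The energy inequality follows from the convexity of $\Phi$ and the lemmas of Mazur and Fatou, applied on compact subsets of $\Om$.
\end{proof}

\subsection{Energy Wells}

We shall use two families of boundary values: either $\bd_\bt=\phi_\bt$ with $N$ knots, as in Section~\ref{sec:several}, or $\bd_t=\psi_t$ with $N=1$. In both cases
\begin{equation}\label{eq:period}
\bd_{\bt+\bk}=\bd_\bt\circ\phi_\bk\qquad\text{for all }\bk\in\Z^N .
\end{equation}
If $S\subset\Om$, then $\AD(\Om,\bd_\bt)$ therefore depends only on $\bt$ modulo $\Z^N$. For a body $\Om$ and $M>0$ let
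\[
\sP:=\{(\bt,\bu):\bt\in[0,1]^N,\ \bu\in\AD(\Om,\bd_\bt),\ \E(\bu)\le M\}.
\]
The next result says that the winding number survives, at bounded energy, when the body is allowed to occupy a small part of $T$. No convexity is needed.

\begin{proposition}\label{prop:wells}
Let $W$ satisfy Hypothesis~\ref{hyp}. Fix a bounded open set $D\supset S$ and $M>0$. Then there are $\delta>0$ and $\varepsilon\in(0,1)$ with the following property. For every body $\Om$ such that
\begin{equation}\label{eq:body}
S\subset\Om\subset D,\qquad|\Om\cap T|<\delta,
\end{equation}
there is a bounded function $\omega:\sP\to\R^N$ that satisfies:
\begin{enumerate}
\item[(a)] $\omega(\bt,\bu)\in\bt+\Z^N$;
\item[(b)] $\omega(\mathbf0,\phi_\bk)=\bk$ whenever $\bk\in\Z^N$ and $\E(\phi_\bk)\le M$;
\item[(c)] if $\bk\in\Z^N$ and $|\bt'-\bt-\bk|+\|\bu'-\bu\|_{2,\Om}<\varepsilon$, then
\[
\omega(\bt',\bu')-\omega(\bt,\bu)=\bt'-\bt-\bk .
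\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $(\bt,\bu)\in\sP$ let $\bv:=\bd_\bt^{-1}\circ\bu$. Then $\bv\in\AD(\Om,\id)$, $\bv=\id$ outside $\Om$, and $\det\nabla\bv=\det\nabla\bu$. By (1) of Hypothesis~\ref{hyp}, $\|\nabla\bv-\bI\|_2\le L$, where $L$ does not depend on the body $\Om\subset D$. Define
\[
\V_L:=\{\bw\in\V:\bw=\id\text{ a.e.\ outside }D,\ \|\nabla\bw-\bI\|_2\le L\}.
\]
This set is compact in the $L^2$-metric. Let $\ell\ge1$ be a Lipschitz constant for all $\phi_\bk$ with $\bk\in\{-1,0,1\}^N$, and choose $L'\ge L$ so that composition with any of these mappings sends $\V_L$ into $\V_{L'}$. By Proposition~\ref{prop:wind}(ii) there is an $\eta>0$ such that
\begin{equation}\label{eq:sep}
\bw,\bw'\in\V_{L'},\quad\|\bw-\bw'\|_2<\eta\quad\Longrightarrow\quad\kappa(\bw)=\kappa(\bw').
\end{equation}
In particular, $\kappa$ is bounded on $\V_L$.

We claim that, if $\delta$ is sufficiently small, then for every such $\bv$ there is a $\bw\in\V_L$ with
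\begin{equation}\label{eq:near}
\|\bv-\bw\|_2<\eta/(4\ell).
\end{equation}
If not, there are bodies $\Om_j\subset D$ with $|\Om_j\cap T|\to0$ and corresponding mappings $\bv_j$ for which \eqref{eq:near} fails. Along a subsequence $\bv_j-\bv_\infty\to\mathbf0$ in $L^2$ and a.e., where $\bv_\infty=\id$ outside $D$ and $\|\nabla\bv_\infty-\bI\|_2\le L$. Since $\bv_j=\id$ on $T\setminus\Om_j$, we have $\bv_\infty=\id$ a.e.\ on $T$.

Next, split $\Om_j$ according to whether or not $\det\nabla\bv_j\le s$. Lemma~\ref{lem:cov} and the energy bound give, for all small $s>0$,
\[
\big|\{\bx\in\Om_j:\bv_j(\bx)\in T\}\big|\le\frac{M}{\lambda(s)}+\frac{|\Om_j\cap T|}{s}.
\]
Let $j\to\infty$ and then $s\to0^+$. By (2) of Hypothesis~\ref{hyp}, the left-hand side tends to zero. Since $\bv_j=\id$ outside $\Om_j$, it follows that $|\{\bx\notin T^i:\bv_j(\bx)\in T^i\}|\to0$ for each $i$. Fatou's lemma then shows that $\bv_\infty(\bx)\notin\operatorname{int}T^i$ for a.e.\ $\bx\notin T^i$. Thus $\bv_\infty\in\V_L$, a contradiction. The claim is proved.

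Define $\omega(\bt,\bu):=\bt+\kappa(\bw)$, with $\bw$ as in \eqref{eq:near}. By \eqref{eq:sep} this does not depend on the choice of $\bw$. The function $\omega$ is bounded and satisfies (a). In the situation of (b) we may take $\bw=\bv=\phi_\bk$, and (b) follows from \eqref{eq:shift}.

Finally, let $(\bt,\bu)$, $(\bt',\bu')$, and $\bk$ be as in (c), with associated mappings $\bv,\bw$ and $\bv',\bw'$. Since $\varepsilon<1$, we have $\bk\in\{-1,0,1\}^N$. By \eqref{eq:period}, $\phi_\bk\circ\bv'=\bd_{\bt'-\bk}^{-1}\circ\bu'$ in $\Om$, while $\phi_\bk\circ\bv'=\id=\bv$ outside $\Om$. By Lemma~\ref{lem:cov}, $\bu$ and $\bu'$ take their values in a fixed bounded set. Hence $\|\phi_\bk\circ\bv'-\bv\|_2\le C\varepsilon$, with $C$ independent of $\Om$, and so
\[
\|\phi_\bk\circ\bw'-\bw\|_2\le\tfrac14\eta+C\varepsilon+\tfrac14\eta<\eta
\]
when $\varepsilon$ is sufficiently small. Now \eqref{eq:sep} and \eqref{eq:shift} give $\kappa(\bw')+\bk=\kappa(\bw)$, which is (c).
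\end{proof}

We next show that the wells force a tie. Let
\[
\mu(\bt):=\inf\{\E(\bu):\bu\in\AD(\Om,\bd_\bt)\}.
\]
The gradients $\nabla\bd_\bt(\bx)$, for $\bt\in[0,1]^N$ and $\bx\in D$, lie in a compact subset of $\SL(3)$. By (3) of Hypothesis~\ref{hyp} we may therefore choose $M$, \emph{before} choosing $\Om$, so that
\begin{equation}\label{eq:M}
M>\sup_{\bt\in[0,1]^N}\int_DW(\nabla\bd_\bt)\dd\bx .
\end{equation}
Then $\mu<M$ for every body $\Om$ with $S\subset\Om\subset D$.

\begin{lemma}\label{lem:tie}
Let $W$, $M$, and $\Om$ be as in Proposition~\ref{prop:wells}, and assume \eqref{eq:M}. Then there are $\bt^*\in\R^N$ and sequences $(\bt^l_j,\bu^l_j)\in\sP$, $l=0,\dots,N$, such that, as $j\to\infty$,
\[
\bt^l_j\to\bt^l\in\bt^*+\Z^N,\qquad\E(\bu^l_j)-\mu(\bt^l_j)\to0,\qquad\bu_j^l\to\bu^l\text{ in }L^2(\Om),
\]
with $\bu^0,\dots,\bu^N$ distinct. If, in addition, $W$ is in Ball's class and $\mu$ is continuous, then each $\bu^l$ is an absolute minimizer in $\AD(\Om,\bd_{\bt^*})$.
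\end{lemma}

\begin{proof}
Let $Y\subset\R^N$ be the set of all limits of $\omega(\bt_j,\bu_j)$ along sequences in $\sP$ with $\E(\bu_j)-\mu(\bt_j)\to0$. This set is bounded, and a diagonal argument shows that it is closed. For each $\bt\in[0,1]^N$, a minimizing sequence in $\AD(\Om,\bd_\bt)$ yields a point of $Y\cap(\bt+\Z^N)$. The integer translates of $Y$ therefore cover $\R^N$.

Apply Proposition~\ref{prop:Leb} to a cube whose side is larger than the diameter of $Y$. We obtain a point $\bt^*$ that lies in $N+1$ of the translates. In other words, $Y$ contains distinct points $\by^0,\dots,\by^N\in\bt^*+\Z^N$. Choose sequences $(\bt^l_j,\bu^l_j)$ that give rise to these points, and pass to subsequences so that $\bt^l_j$ converges and $\bu^l_j$ converges in $L^2(\Om)$. By Proposition~\ref{prop:wells}(a), $\bt^l\in\bt^*+\Z^N$. If $\bu^l=\bu^{l'}$, then Proposition~\ref{prop:wells}(c), with $\bk=\bt^{l'}-\bt^l$ and $j\to\infty$, gives $\by^l=\by^{l'}$. Thus the $\bu^l$ are distinct.

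Under the additional assumptions, Lemma~\ref{lem:lsc} shows that $\bu^l\in\AD(\Om,\bd_{\bt^*})$ and that $\E(\bu^l)\le\lim\mu(\bt^l_j)=\mu(\bt^*)$.
\end{proof}

\section{Nonuniqueness of Minimizers}\label{sec:main}

\begin{theorem}\label{thm:ball}
Let $W$ be in Ball's class and let $n\ge1$. Then there is a body $\Om$, whose closure is diffeomorphic to a closed ball, such that:
\begin{enumerate}
\item[(a)] there is a smooth volume-preserving diffeomorphism $\bd$ of $\R^3$, with $\bd(\Om)=\Om$, for which $\E$ has at least two absolute minimizers in $\AD(\Om,\bd)$; and
\item[(b)] $\E$ has at least $n$ local minimizers in $\AD(\Om,\id)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:many}
Let $W$ satisfy Hypothesis~\ref{hyp} and \eqref{eq:growth}. Let $\Om^*$ be any body, $U$ any neighborhood of a point of $\partial\Om^*$, and $N\ge1$. Then there are a body $\Om\subset\Om^*$ and a smooth volume-preserving diffeomorphism $\bd$ of $\R^3$ such that:
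\begin{enumerate}
\item[(i)] $\overline\Om$ is diffeomorphic to $\overline{\Om^*}$, $\Om\setminus U=\Om^*\setminus U$, and $\bd=\id$ outside $U$;
\item[(ii)] $\E$ has $N+1$ minimizing sequences in $\AD(\Om,\bd)$ that converge in $L^2(\Om)$ to distinct limits.
\end{enumerate}
If $W$ is in Ball's class, these limits are $N+1$ distinct absolute minimizers.
\end{theorem}

\begin{remark}
1.~Suppose that $\Phi$ is strictly convex where it is finite. Then Jensen's inequality shows that $\id$ is the only absolute minimizer in $\AD(\Om,\id)$. The other local minimizers in Theorem~\ref{thm:ball}(b) are therefore metastable states of a body whose boundary has not been moved. This should be compared with the uniqueness theorems of \cite{KS84,Ta03} for star-shaped bodies.

2.~Conclusion (ii) of Theorem~\ref{thm:many} requires no convexity. It applies to the neo-Hookean material, which is not in Ball's class.

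3.~If $W(\bI)=0$, the minimum energy in Theorem~\ref{thm:many} is at most $C|U|$, where $C$ depends only on $W$. Nonuniqueness thus occurs at arbitrarily small total energy.
\end{remark}

\begin{remark}
The bodies that we construct depend on $W$ and are far from convex. We do not decide whether every material has two absolute minimizers on a round ball. Nor do we assert that the minimizers are smooth. Their regularity, and even the validity of the weak Euler--Lagrange equations, are separate problems in \cite{Ba02}.
\end{remark}

\begin{remark}
Neither (1) nor (2) of Hypothesis~\ref{hyp} can simply be dropped. The following two densities are polyconvex, frame indifferent, isotropic, and minimized precisely on $\SO(3)$.

The density $|\bF|^4-12\det\bF+3$, defined on all of $\M$, does not resist total compression. On each Dirichlet class in $W^{1,4}$ its integral is strictly convex, so the minimizer is unique.

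The density $(|\bF^{-1}|^4+3)\det\bF$ satisfies (2) but not (1). The energy of a diffeomorphism $\bu$ is $\int_{\bu(\Om)}(|\nabla\bu^{-1}|^4+3)\dd\by$, which is strictly convex in $\bu^{-1}$. By Shield's inverse deformation theorem \cite{Sh67}, the inverse of a smooth equilibrium is a critical point of this integral. Each displacement problem therefore has at most one equilibrium that is a smooth diffeomorphism.
\end{remark}

In both proofs we use the following standard fact. If one removes from a compact $3$-manifold a smooth $3$-cell that meets the boundary in a disk, and rounds the edges, then the diffeomorphism type is unchanged.

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
We use one knot, $\bd_t=\psi_t$, and $D=B_5$. Choose $M$ so that \eqref{eq:M} holds and $\int_DW(\nabla\phi_k)\dd\bx\le M$ for $k=1,\dots,n$. Let $\delta$ and $\varepsilon$ be given by Proposition~\ref{prop:wells}.

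\emph{Step 1: the bodies.} Fix $h\in(0,1/4)$ with $2\pi a^2h<\delta$. Remove from $B_4$ all points with $r\le3a/2$, except those in the slab $|x_3-7/2|<h$. The resulting set has four circular edges. Round them, preserving the rotational symmetry about the $x_3$-axis, within the region $\{3<|\bx|<9/2,\ a<r<2a\}$, and call the result $\Om_0$. It is obtained from a ball by removing two $3$-cells, each of which meets the boundary in a disk. Hence $\overline{\Om}_0$ is diffeomorphic to a closed ball. Also $S\subset\Om_0$ and $|\Om_0\cap T|=2\pi a^2h$.

Let $\varrho$ be the signed distance to $\partial\Om_0$, positive outside, and set $\Om_s:=\{\varrho<s\}$. If $s_0>0$ is small, then for $|s|\le s_0$ the set $\overline{\Om}_s$ is diffeomorphic to a closed ball and $\Om_s$ satisfies \eqref{eq:body}. Near the part of $\partial\Om_0$ in $B_3$ we have $\varrho=3a/2-r$. Near the remaining part $\varrho$ is rotationally symmetric. By Lemma~\ref{lem:twist}(ii), after decreasing $s_0$ if necessary,
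\begin{equation}\label{eq:tangent}
\bY\cdot\nabla\varrho=0\quad\text{in }\{|\varrho|\le s_0\}.
\end{equation}
In particular, $\psi_t(\Om_s)=\Om_s$ for all $t$.

\emph{Step 2: continuity of the minimum energy.} Let $\mu(s,t)$ be the infimum of the energy in $\AD(\Om_s,\psi_t)$. It has period one in $t$ and takes values in $[0,M]$. We have assumed no upper bound on $W$, so we cannot change the boundary values by composition. Instead we add a layer of material. We claim that for each $L\ge1$ there is a $C_L\ge0$ such that
\begin{equation}\label{eq:cone}
\mu(s',t')\le\mu(s,t)+C_L(s'-s)\quad\text{if }-s_0\le s<s'\le s_0\text{ and }|t'-t|\le L(s'-s).
\end{equation}
To see this, extend $\bu\in\AD(\Om_s,\psi_t)$ to $\Om_{s'}$ by
\[
\bu(\bx):=\psi_{\theta(\bx)}(\bx),\qquad\theta(\bx):=t+(t'-t)\frac{\varrho(\bx)-s}{s'-s},\qquad\bx\in\Om_{s'}\setminus\Om_s .
\]
Since $\psi$ is the flow of $\bY$, the gradient of $\bu$ in the layer is
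\[
\nabla\bu=(\nabla\psi_\theta)\big(\bI+\bY\otimes\nabla\theta\big).
\]
By \eqref{eq:tangent} its determinant is one. It is bounded by a constant that depends only on $L$, because $|\nabla\theta|\le L$ and, in the layer, $\psi_t$ is periodic in $t$. Thus the extension belongs to $\AD(\Om_{s'},\psi_{t'})$. The layer has volume at most $C(s'-s)$, so (3) of Hypothesis~\ref{hyp} gives \eqref{eq:cone}.

By Lemma~\ref{lem:app} in the Appendix, \eqref{eq:cone} implies that $\mu(s,\cdot)$ is continuous for a.e.\ $s$. Fix such an $s$ and let $\Om:=\Om_s$.

\emph{Step 3: absolute minimizers.} Lemma~\ref{lem:tie}, with $N=1$, yields a $t^*$ for which there are two distinct absolute minimizers in $\AD(\Om,\psi_{t^*})$. This proves (a).

\emph{Step 4: local minimizers.} For $k=1,\dots,n$ let
\[
\mathcal W_k:=\{\bu\in\AD(\Om,\id):\E(\bu)\le M,\ \omega(0,\bu)=k\}.
\]
These sets are disjoint, and $\phi_k\in\mathcal W_k$ by Proposition~\ref{prop:wells}(b). By Lemma~\ref{lem:lsc} and Proposition~\ref{prop:wells}(c), $\E$ attains its infimum over $\mathcal W_k$ at some $\bu_k\in\mathcal W_k$. Suppose that $\bv\in\AD(\Om,\id)$ satisfies $\|\bv-\bu_k\|_{2,\Om}<\varepsilon$. Either $\E(\bv)>M$ or, by Proposition~\ref{prop:wells}(c), $\bv\in\mathcal W_k$. In both cases $\E(\bv)\ge\E(\bu_k)$. This proves (b).
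\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
After shrinking $U$ we may assume that it is open and that $U\cap\Om^*$ is connected. Place the $N$ balls of Section~\ref{sec:several} in $U\cap\Om^*$. Take $\bd_\bt=\phi_\bt$ and $D=\Om^*$, choose $M$ as in \eqref{eq:M}, and let $\delta$ be given by Proposition~\ref{prop:wells}.

In the $i$-th ball consider the copy of the solid torus $\{r\le3a/2\}$. Delete from it a slice so thin that its volume is less than $\delta/N$. What remains is a $3$-cell. Join it to $U\cap\partial\Om^*$ by a thin solid tube in $U$. These tubes can be chosen to avoid $S$, one another, and the cells except at their points of attachment. Remove the $N$ cells and their tubes from $\Om^*$ and round the edges, away from $S\cup T$. The resulting body $\Om$ satisfies \eqref{eq:body}, and (i) holds with $\bd=\phi_\bt$ for any $\bt$.

For $\bt,\bt'\in[0,1]^N$ the diffeomorphism $\xi:=\phi_{\bt'}\circ\phi_\bt^{-1}$ preserves volume and satisfies $|\nabla\xi-\bI|\le C|\bt'-\bt|$. If $\bu\in\AD(\Om,\phi_\bt)$, then $\xi\circ\bu\in\AD(\Om,\phi_{\bt'})$. When $|\bt'-\bt|$ is small, \eqref{eq:growth} gives
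\begin{equation}\label{eq:lip}
\E(\xi\circ\bu)\le\E(\bu)+C|\bt'-\bt|\big(\E(\bu)+|\Om|\big).
\end{equation}
Hence $\mu$ is continuous. Let $\bt^*$ and $(\bt^l_j,\bu^l_j)$ be given by Lemma~\ref{lem:tie} and set $\bd:=\phi_{\bt^*}$. By \eqref{eq:lip}, the mappings
\[
\phi_{\bt^l}\circ\phi_{\bt^l_j}^{-1}\circ\bu^l_j,\qquad j=1,2,\dots,
\]
form a minimizing sequence in $\AD(\Om,\phi_{\bt^l})=\AD(\Om,\bd)$. This sequence converges to $\bu^l$ in $L^2(\Om)$, which proves (ii). The last assertion is that of Lemma~\ref{lem:tie}.
\end{proof}

\section{Deformations with Small Strain}\label{sec:small}

The strain bound in John's theorem \cite{Jo72} depends on the shape of the body. One might therefore wonder whether complicated bodies allow nonuniqueness at small strain. For the displacement problem they do not. The proof below adds a null Lagrangian to the energy, a device used for related purposes by Zhang \cite{Zh91} and by Conti, Dolzmann, Kirchheim, \& M\"uller \cite{CDKM06}. We write $\bH_{\mathrm s}$ and $\bH_{\mathrm a}$ for the symmetric and skew parts of $\bH$.

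\begin{proposition}
Let $W$ be frame indifferent and of class $C^2$ near $\SO(3)$. Suppose that $\DD W(\bI)=\mathbf0$ and $\DD^2W(\bI)[\bH,\bH]\ge\beta|\bH_{\mathrm s}|^2$ for some $\beta>0$. Then there is an $\varepsilon>0$, depending only on $W$, with the following property. Let $U\subset\R^3$ be any bounded open set. Let $\bu,\bv\in W^{1,\infty}(U;\R^3)$ have gradients within distance $\varepsilon$ of $\SO(3)$ a.e., with $\bu-\bv\in W^{1,2}_0(U;\R^3)$. If both are weak solutions of $\operatorname{Div}\DD W(\nabla\bu)=\mathbf0$, then $\bu=\bv$.
\end{proposition}

\begin{proof}
We claim that, if $\bF$ and $\bG$ are sufficiently close to $\SO(3)$ and $\bH:=\bF-\bG$, then
\begin{equation}\label{eq:john}
\big(\DD W(\bF)-\DD W(\bG)\big):\bH+\beta\,\bG:\cof\bH\ge\tfrac14\beta|\bH|^2 .
\end{equation}
Suppose that \eqref{eq:john} fails along sequences $\bF_j\to\bR'\in\SO(3)$ and $\bG_j\to\bR\in\SO(3)$. If $\bR'\ne\bR$, let $\bQ:=\bR^{\mathrm T}\bR'$. Since $\DD W$ vanishes on $\SO(3)$, the left-hand side tends to
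\[
\beta\tr\cof(\bQ-\bI)=\tfrac12\beta|\bQ-\bI|^2=\tfrac12\beta|\bR'-\bR|^2,
\]
a contradiction. If $\bR'=\bR$, we may assume that $\bH_j/|\bH_j|\to\bR\bM$ with $|\bM|=1$. The left-hand side, divided by $|\bH_j|^2$, then tends to
\[
\DD^2W(\bI)[\bM,\bM]+\tfrac12\beta\big((\tr\bM)^2-|\bM_{\mathrm s}|^2+|\bM_{\mathrm a}|^2\big)\ge\tfrac12\beta,
\]
again a contradiction. This proves \eqref{eq:john}.

Now take $\bF=\nabla\bu$ and $\bG=\nabla\bv$ and integrate over $U$. The first term integrates to zero by the equilibrium equations. So does the second: $\int_U\nabla\bv:\cof\nabla\bw\dd\bx=0$ for $\bw\in C_c^\infty(U;\R^3)$ by Piola's identity, and hence for all $\bw\in W^{1,2}_0(U;\R^3)$. Thus $\nabla\bu=\nabla\bv$ a.e., and so $\bu=\bv$.
\end{proof}

\appendix

\section{A Continuity Lemma}

\begin{lemma}\label{lem:app}
Let $\mu:[-s_0,s_0]\times\R\to[0,M]$ have period one in its second variable. Suppose that, for each $L\ge1$, it satisfies \eqref{eq:cone} with some $C_L\ge0$. Then $\mu(s,\cdot)$ is continuous for a.e.\ $s$.
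\end{lemma}

\begin{proof}
The function $\nu(s,t):=\mu(s,t)-C_1s$ also satisfies \eqref{eq:cone}. It is nonincreasing in $s$, with total decrease at most $V:=M+2C_1s_0$. Fix $\eta>0$, and let $J$ be the set of $s$ for which the oscillation of $\nu(s,\cdot)$ at some point exceeds $\eta$. It suffices to show that $J$ is a null set.

Fix $L\ge1$ and an integer $n$ so large that $\varepsilon:=1/(Ln)$ satisfies $4C_L\varepsilon<\eta/2$. Let $t_i:=i/n$ and $s_j:=j\varepsilon$. Suppose that $s\in J\cap[s_j,s_{j+1}]$ and that $[s_{j-1},s_{j+2}]\subset[-s_0,s_0]$. By periodicity there are an $i\in\{0,\dots,n-1\}$ and points $t,t'$ within $1/n=L\varepsilon$ of $t_i$ such that $\nu(s,t')-\nu(s,t)>\eta$. By \eqref{eq:cone},
\[
\nu(s,t')\le\nu(s_{j-1},t_i)+2C_L\varepsilon,\qquad\nu(s_{j+2},t_i)\le\nu(s,t)+2C_L\varepsilon .
\]
Consequently
\[
\nu(s_{j-1},t_i)-\nu(s_{j+2},t_i)>\eta/2 .
\]
For each $i$, monotonicity allows this inequality for at most $6V/\eta$ values of $j$. The outer measure of $J$ is therefore at most
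\[
\frac{6V}{\eta}\,n\varepsilon+4\varepsilon=\frac{6V}{\eta L}+4\varepsilon .
\]
Let $n\to\infty$ and then $L\to\infty$.
\end{proof}

\end{document}
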